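\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat{\ZZ}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\p}{\mathfrak p}
\newcommand{\calD}{\mathcal D}
\newcommand{\calI}{\mathcal I}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

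\begin{document}
\title{The inverse Galois problem for $\PSL_2(\ZZ/N\ZZ)$ and for powers of $\PSL_2(\FF_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zywina realized $\PSL_2(\FF_p)$ as a Galois group over $\QQ$ for every prime $p\geq5$. We realize $\SL_2(\ZZ/N\ZZ)/\{\pm I\}$ for every positive integer $N$, and indeed the profinite group $\SL_2(\Zhat)/\{\pm I\}$. We also prove that, for every prime $p\geq 5$, there are at least fifty linearly disjoint extensions of $\QQ$ with group $\PSL_2(\FF_p)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement}
Say that a profinite group \defi{occurs} over a field $K$ if it is the Galois group of an extension of $K$. Every finite group is expected to occur over $\QQ$. For a commutative ring $R$, put $\PSL_2(R):=\SL_2(R)/\{\pm I\}$. The groups $\PSL_2(\ZZ/N\ZZ)$ are a classical test case. They are the Galois groups of the coverings of modular curves $X(N)\to X(1)$, but specializing these coverings only realizes them over $\QQ(\mu_N)$.

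Shih \cite{Shih} showed that $\PSL_2(\FF_p)$ is the group of a regular extension of $\QQ(t)$ when one of $2,3,7$ is not a square modulo $p$. Malle \cite{Malle} added $5$ to this list; see \cite[\S1]{Clark} for this formulation. For such $p$, every power of $\PSL_2(\FF_p)$ occurs over $\QQ$ by Hilbert's irreducibility theorem. Clark \cite{Clark} treated several hundred further primes. Zywina \cite{Z1} then proved that $\PSL_2(\FF_p)$ occurs over $\QQ$ for all $p\geq5$, using an elliptic surface. He later gave a second proof with a newform of weight $3$ and level $27$ \cite{Z2}. Each of his constructions supplies one extension for each $p$.

We strengthen Zywina's theorem in two ways. First, the modulus need not be prime.

\begin{theorem}\label{T:main}
The group $\PSL_2(\Zhat)$ occurs over $\QQ$. In particular, $\PSL_2(\ZZ/N\ZZ)$ occurs over $\QQ$ for every integer $N\geq1$. Moreover, $\SL_2(\Zhat)$ occurs over $\QQ(\sqrt{-3})$.
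\end{theorem}

\begin{corollary}\label{C:rings}
Let $R$ be a finite commutative ring whose residue fields are prime fields of pairwise distinct characteristics. Then $\PSL_2(R)$ occurs over $\QQ$.
\end{corollary}

Second, each of the simple groups occurs many times.

\begin{theorem}\label{T:powers}
For every prime $p\geq5$, the group $\PSL_2(\FF_p)^{50}$ occurs over $\QQ$. So does $\PSL_2(\ZZ_p)^{50}$.
\end{theorem}

\begin{remark}
(i) For composite $N$, the group $\PSL_2(\ZZ/N\ZZ)$ is in general a non-split central extension of the product of its prime power analogues. It is therefore not enough to treat the primes separately. When $N$ is prime to $30$, its realization is a quick consequence of \cite{Z2}. The work in Theorem~\ref{T:main} lies at $2$, $3$ and $5$.

(ii) Dieulefait, Tsaknias and Vila have found other examples of odd weight; see \cite[\S1.1]{Z2}. We know of no published result that gives more than two $\PSL_2(\FF_p)$-extensions for all $p$.

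(iii) One expects Theorem~\ref{T:powers} to hold with every exponent, and we do not prove this. The number $50$ comes from a finite list of newforms and is not claimed to be optimal. We also do not realize $\SL_2(\Zhat)$ over $\QQ$. Even $\SL_2(\FF_p)$ has been realized only for a few small $p$; see \cite{Kar}.
\end{remark}

\subsection{The representations}
All homomorphisms are continuous. For a prime $\ell$ and a homomorphism $\vartheta$ from $\Gal_\QQ:=\Gal(\Qbar/\QQ)$ to $\PSL_2(\ZZ_\ell)$ or $\PSL_2(\FF_\ell)$, let
\[
\delta(\vartheta)\in H^2(\Gal_\QQ,\{\pm1\})=\Br(\QQ)[2]
\]
be the obstruction to lifting $\vartheta$ to $\SL_2$ (in the second case we take $\ell$ odd). Let $(-1,-3)$ be the class of the quaternion algebra ramified exactly at $3$ and $\infty$. Theorem~\ref{T:main} will be obtained by gluing the following homomorphisms.

\begin{theorem}\label{T:local}
For every prime $\ell$, there is a surjection $\vartheta_\ell\colon\Gal_\QQ\to\PSL_2(\ZZ_\ell)$ with $\delta(\vartheta_\ell)=(-1,-3)$.
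\end{theorem}

\subsection{The newforms}
An \defi{entry} of Table~\ref{Tab} consists of the values $k,M,m$ on one of its twenty lines and one of the integers $S$ on that line. The last column attaches an integer $e$ to each entry, and these integers add up to $59$. The \defi{newforms of an entry} are the normalized newforms of weight $k$ and level $MS$ whose nebentypus is a character modulo $M$ of order $m$. All these characters are odd, and they are primitive except when $(M,m)=(9,2)$. Let $\calF$ be the set of newforms of all the entries.

\begin{table}[ht]
\[
\begin{array}{c|c|l|l}
k&(M,m)&S&e\\ \hline
3&(3,2)&5,10,14&1,2,2\\
3&(4,2)&3&1\\
3&(5,4)&2,3,6&1,2,2\\
3&(7,2)&3,6,30&1,2,4\\
3&(7,6)&2,6,10&2,2,4\\
3&(9,2)&2,5,7,14&1,2,2,2\\
3&(9,6)&1,2&1,2\\
3&(11,2)&2,6&1,2\\
3&(13,4)&2&1\\
3&(19,2)&2&1
\end{array}
\qquad\qquad
\begin{array}{c|c|l|l}
k&(M,m)&S&e\\ \hline
3&(19,6)&2&2\\
5&(3,2)&2,10&1,2\\
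5&(7,2)&6&2\\
5&(7,6)&2&2\\
5&(9,2)&1,5&1,2\\
7&(3,2)&2&1\\
7&(9,2)&1,2&1,1\\
9&(3,2)&2&1\\
9&(9,2)&1&1\\
11&(9,2)&2&1
\end{array}
\]
\caption{The newforms in $\calF$.}\label{Tab}
\end{table}

\begin{theorem}\label{T:forms}
Let $p>7$ be a prime modulo which $2$, $3$, $5$ and $7$ are squares, and let $\p$ be a prime of $\Qbar$ over $p$. For each $f\in\calF$, the projective representation of $f$ modulo $\p$ cuts out a $\PSL_2(\FF_p)$-extension of $\QQ$. At least $50$ distinct fields arise in this way.
\end{theorem}

\section{Basic properties and an overview}\label{S:basics}

The lemmas of this section are proved in Appendix~\ref{A}. We write $\calD_v\supseteq\calI_v$ for decomposition and inertia groups in $\Gal_\QQ$. We write $\Frob_q$ for an arithmetic Frobenius and $\chi_\ell$ for the $\ell$-adic cyclotomic character or its reduction.

\subsection{Obstructions and independence}

\begin{lemma}\label{L:obs}
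Let $\ell$ be odd and let $\vartheta\colon\Gal_\QQ\to\PSL_2(\FF_\ell)$ be a homomorphism. Let $\delta_v$ be the component of $\delta(\vartheta)$ at a place $v$.
\begin{enumerate}[\upshape(i)]
\item If $v$ is finite and $\vartheta(\calI_v)$ has odd order, then $\delta_v$ is trivial.
\item If $\vartheta(\calD_v)$ has a subgroup of odd order and index $2$, with fixed field $\QQ_v(\sqrt d)$, then $\delta_v=(-1,d)_v$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:indep}
Let $L_1,L_2,\ldots$ be Galois extensions of $\QQ$. Suppose that no group of prime order is a quotient of two of the groups $\Gal(L_i/\QQ)$. Suppose also that no Galois extension with non-abelian simple group lies in two of the $L_i$. Then the compositum has Galois group $\prod_i\Gal(L_i/\QQ)$.
\end{lemma}

We also use \defi{Serre's lemma} \cite[IV, \S3.4]{Serre68}: for $\ell\geq5$, no proper closed subgroup of $\SL_2(\ZZ_\ell)$ maps onto $\SL_2(\FF_\ell)$.

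\subsection{Properties of the newforms}\label{SS:newforms}
Take $p$ and $\p$ as in Theorem~\ref{T:forms}. Since $2$, $3$ and $5$ are squares modulo $p$, we have $p\equiv\pm1,\pm49\pmod{120}$. The primes below $311$ in these classes are $71$, $191$, $239$ and $241$, and $7$ is a square modulo none of them. Hence
\[
p\geq311.
\]
Put $\Omega:=\QQ(i,\sqrt2,\sqrt3,\sqrt5,\sqrt7)$. This field contains $\mu_{24}$ and is unramified at $p$, and $p$ splits completely in its maximal real subfield $\Omega^+$.

Take $f\in\calF$, with Fourier coefficients $a_n=a_n(f)$ and nebentypus $\varepsilon=\varepsilon_f$. Let $r$ be the prime dividing $M$. Let $\rho_f\colon\Gal_\QQ\to\GL_2(\Qbar_p)$ be Deligne's representation at $\p$, and let $\bar\rho_f$ be its semisimplified reduction. We have $\det\rho_f=\varepsilon\chi_p^{k-1}$. For a prime $q\nmid MSp$, the representation $\rho_f$ is unramified at $q$ and
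\begin{equation}\label{E:good}
\tr\rho_f(\Frob_q)=a_q,\qquad \overline{a_q}=\varepsilon(q)^{-1}a_q,\qquad |a_q|\leq2q^{(k-1)/2}.
\end{equation}
In particular, the complex conjugate form $\bar f$ has $\rho_{\bar f}\cong\rho_f\otimes\varepsilon^{-1}$.

\begin{lemma}\label{L:ram}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item For a prime $q\mid S$, we have $a_q^2=\varepsilon(q)q^{k-2}$. The group $\rho_f(\calI_q)$ is unipotent, and $\rho_f(\Frob_q)$ has eigenvalues $a_q$ and $qa_q$.
\item If $(M,m)\neq(9,2)$, then $\rho_f|_{\calI_r}\cong1\oplus\varepsilon$.
\item If $(M,m)=(9,2)$, then $\rho_f|_{\calI_3}\cong\theta\oplus\theta^3$ with $\theta$ of order $8$. Fix $\tau\in\calI_3$ generating the tame quotient and put $b(f):=\tr\rho_f(\tau)$. Then $b(f)^2=-2$, and $b(\sigma f)=\sigma b(f)$ for all $\sigma\in\Gal_\QQ$.
\item The semisimplification of $\bar\rho_f|_{\calI_p}$ is $1\oplus\chi_p^{k-1}$ or $\omega^{k-1}\oplus\omega^{p(k-1)}$, where $\omega$ is a fundamental character of level $2$. The ratio of the two characters has order at least $31$.
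\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:field}
The newforms of an entry make up a single Galois orbit. Their coefficient field is a non-real subfield of $\Omega$ of degree $2e$. It is generated by the values of $\varepsilon$, the $a_q$ with $q\mid S$, and, when $(M,m)=(9,2)$, the number $b(f)$.
\end{lemma}

Thus $\calF$ consists of $59$ pairs $\{f,\bar f\}$.

\subsection{Brief overview}
In \S\ref{S:27} we use Zywina's newform of level $27$ to construct $\vartheta_\ell$ for $\ell\geq7$ and for $\ell=2$. For $\ell=3$ and $5$, we build an $\mathfrak A_4$-extension and an $\mathfrak A_5$-extension with the same obstruction (\S\ref{S:35}). These are lifted to $\ZZ_\ell$ by the deformation argument of \S\ref{S:lift}.

For Theorem~\ref{T:powers}, we follow Zywina in using odd weight. The local components of a newform force certain square roots into its coefficient field; Dieulefait and Wiese \cite{DW} use a similar principle to force cyclotomic subfields. The spaces in Table~\ref{Tab} are so small that these forced numbers generate the whole field. Such a form yields $\PSL_2(\FF_p)$ when $2$, $3$, $5$ and $7$ are all squares modulo $p$, which is exactly the case left open by Shih and Malle. No Fourier coefficient of a form in $\calF$ has to be computed.

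\section{The newform of level $27$}\label{S:27}

We use the following facts from \cite[\S1.2]{Z2}; the form goes back to Serre \cite[\S5.5]{Serre87}. There is a newform of weight $3$, level $27$, nebentypus $\varepsilon=\left(\frac{-3}{\cdot}\right)$ and coefficient field $\QQ(i)$ with
\[
a_5=-3i,\qquad a_7=5,\qquad a_{13}=-10.
\]
For a prime $q\neq3$, we have $a_q\in\ZZ$ if $\varepsilon(q)=1$ and $a_q\in i\ZZ$ otherwise. Let $\mathcal O$ be the completion of $\ZZ[i]$ at a prime over $\ell$, and let $\rho\colon\Gal_\QQ\to\GL_2(\mathcal O)$ be the attached representation. For $\ell\geq7$, its reduction has projective image isomorphic to $\PSL_2(\FF_\ell)$.

\begin{proposition}\label{P:27}
Theorem~\ref{T:local} holds for $\ell=2$ and for $\ell\geq7$.
\end{proposition}
\begin{proof}
Put $\mu(\sigma)=1$ if $\varepsilon(\sigma)=1$ and $\mu(\sigma)=i$ otherwise. Define
\[
s(\sigma):=\mu(\sigma)^{-1}\chi_\ell(\sigma)^{-1}\rho(\sigma)\in\SL_2(\mathcal O).
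\]
Then $s(\sigma)s(\sigma')=c(\sigma,\sigma')s(\sigma\sigma')$, where
\begin{equation}\label{E:cocycle}
c(\sigma,\sigma')=\begin{cases}-1&\text{if }\varepsilon(\sigma)=\varepsilon(\sigma')=-1,\\ \phantom{-}1&\text{otherwise.}\end{cases}
\end{equation}
The class of $c$ is $\varepsilon\cup\varepsilon=(-3,-3)=(-1,-3)$.

The matrices $\pm s(\sigma)$ form a compact group $G$, and its traces lie in $\ZZ_\ell$ by the Chebotarev density theorem. If the reduction of $\rho$ is absolutely irreducible, then $G$ is therefore conjugate to a subgroup of $\SL_2(\ZZ_\ell)$ by \cite[Th\'eor\`eme~2]{Car94}. It suffices to check this irreducibility and to show that the subgroup is all of $\SL_2(\ZZ_\ell)$. For $\ell\geq7$, both follow from the facts above and Serre's lemma.

Now let $\ell=2$. The reduction $\bar\rho$ takes values in $\SL_2(\FF_2)\cong\mathfrak S_3$, where the elements of trace $1$ are exactly those of order $3$. So $\bar\rho(\Frob_5)$ and $\bar\rho(\Frob_7)$ have order $3$, and $\bar\rho(\Frob_{13})$ does not. The only cyclic cubic field unramified outside $6$ is the real subfield of $\QQ(\mu_9)$, in which $13$ is inert. Hence $\bar\rho$ is surjective, and we may assume $G\subseteq\SL_2(\ZZ_2)$.

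The quadratic field cut out by $\bar\rho$ is $\QQ(\sqrt d)$ with $d\in\{-1,\pm2,\pm3,\pm6\}$. Since $5$ and $7$ split in it, we have $d=-6$. The prime $13$ is inert in this field, so $A:=s(\Frob_{13})$ has order $2$ modulo $2$. As $\tr A=-10/13\equiv2\pmod4$, we get
\[
A^2=(\tr A)A-I\equiv I+2(A-I)\pmod4,
\]
and $A-I$ is a non-zero nilpotent matrix modulo $2$.

There are three non-zero nilpotent matrices over $\FF_2$. They are conjugate under $\SL_2(\FF_2)$ and form a basis of the matrices of trace $0$. So $G$ contains three elements $I+2X$ whose matrices $X$ reduce to this basis. For $n\geq0$ we have $(I+2X)^{2^n}\equiv I+2^{n+1}X\pmod{2^{n+2}}$, because $X^2\equiv0\pmod2$. Thus $G$ fills out every successive quotient of the congruence filtration, and $G=\SL_2(\ZZ_2)$.
\end{proof}

\section{Lifting to $\ZZ_\ell$}\label{S:lift}

The next proposition is an application of Ramakrishna's method \cite{Ram}, in the form given to it by Taylor \cite{Taylor}. We give the details because we need $\ell=3$ and $\ell=5$, and because we cannot enlarge the coefficient ring.

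\begin{proposition}\label{P:lift}
Let $\ell$ be odd and let $\bar\vartheta\colon\Gal_\QQ\to\PSL_2(\FF_\ell)$ be a surjection, cutting out the field $L$. If $\ell=3$, assume that $L$ is not real, is unramified at $2$, and has completion $\QQ_3(\sqrt3)$ at $3$. Then $\bar\vartheta$ lifts to a surjection $\Gal_\QQ\to\PSL_2(\ZZ_\ell)$.
\end{proposition}

Let $W$ be the space of $2\times2$ matrices over $\FF_\ell$ of trace $0$, with $\Gal_\QQ$ acting by conjugation through $\bar\vartheta$. It is irreducible and self-dual. The abelianization of $\PSL_2(\FF_\ell)$ is an $\ell$-group, so
\[
\Delta:=\Gal(L(\mu_\ell)/\QQ)=\PSL_2(\FF_\ell)\times\FF_\ell^\times.
\]
The second factor acts trivially on $W$ and has no non-zero invariants on $W(1)$. Hence $W\not\cong W(1)$ and $H^1(\Delta,W(1))=0$.

\subsection{Local conditions}
We consider lifts of $\bar\vartheta|_{\calD_v}$ to $\PSL_2(A)$, where $A$ is an Artin local $\ZZ_\ell$-algebra with residue field $\FF_\ell$. As $\ell$ is odd, these are the same as lifts to $\PGL_2(A)$. We describe three formally smooth deformation conditions and their tangent spaces $\calL_v\subseteq H^1(\calD_v,W)$. Put $h_v:=\dim H^0(\calD_v,W)$.

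\smallskip
(a) At $v=\ell$, allow all lifts. We claim that $H^0(\calD_\ell,W(1))=0$. Otherwise $\chi_\ell|_{\calD_\ell}$ modulo $\ell$ would factor through $\bar\vartheta$. For $\ell\geq5$ this is impossible, since no element of $\PSL_2(\FF_\ell)$ has order divisible by $\ell-1$. For $\ell=3$ it is impossible since $\mu_3\not\subseteq\QQ_3(\sqrt3)$. By local duality, $H^2(\calD_\ell,W)=0$. The condition is therefore formally smooth, and $\dim\calL_\ell=h_\ell+3$.

\smallskip
(b) At a prime $q\neq\ell$ with $\ell\nmid|\bar\vartheta(\calI_q)|$, allow the lifts that are trivial on $\calI_q\cap\ker\bar\vartheta$. The corresponding quotient of $\calD_q$ has $\ell$-cohomological dimension $1$, so the condition is formally smooth. The space $\calL_q$ consists of the unramified classes and has dimension $h_q$.

\smallskip
(c) Let $q\neq\ell$ be a prime of one of two kinds. Either $\ell$ divides $|\bar\vartheta(\calI_q)|$, or $q$ is \defi{auxiliary}, which means that $q$ is unramified in $L$, that $q\equiv1\pmod\ell$, and that $\bar\vartheta(\Frob_q)$ has order $\ell$.

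In the first case $\bar\vartheta(\calI_q)$ is cyclic. For $\ell=3$, this holds because $q\geq5$ and so the ramification is tame. For $\ell\geq5$, the solvable group $\bar\vartheta(\calI_q)$ lies in a Borel subgroup. The image of wild inertia is normal of order prime to $\ell$, so it centralizes the subgroup of order $\ell$ and is trivial. Being cyclic, $\bar\vartheta(\calI_q)$ has order exactly $\ell$.

In both cases, then, $\bar\vartheta|_{\calD_q}$ is tame. Choose generators $\sigma,\tau$ of the tame quotient of $\calD_q$, with $\tau$ generating inertia and $\sigma\tau\sigma^{-1}=\tau^q$. In a suitable basis, and for a square root $\sqrt q\in\ZZ_\ell$, the representation has the form
\begin{equation}\label{E:St}
\sigma\mapsto\pm\begin{pmatrix}\sqrt q&x\\0&1/\sqrt q\end{pmatrix},\qquad
\tau\mapsto\pm\begin{pmatrix}1&y\\0&1\end{pmatrix},
\end{equation}
with $x$ or $y$ a unit. We allow the lifts that are conjugate, by a matrix reducing to $I$, to a lift of the form \eqref{E:St}.

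The conjugating matrix can be taken to be $\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$. The lift then determines $(x,y,z)$, since the distinguished line is the kernel of $\sigma-\sqrt q$ when $x$ is a unit and of $\tau-1$ when $y$ is a unit. So the allowed lifts are represented by a power series ring in three variables over $\ZZ_\ell$. The coboundaries have dimension $3-h_q$, and hence $\dim\calL_q=h_q$.

If $q$ is auxiliary, then $h_q=1$ and varying $y$ gives a ramified class. So $\calL_q$ contains no non-zero unramified class.

\subsection{Proof of Proposition~\ref{P:lift}}
Let $\Sigma$ consist of $\ell$, $\infty$, the primes ramified in $L$, and finitely many auxiliary primes. Impose the conditions above at the primes of $\Sigma$. Let $n$ and $n^*$ be the dimensions of the resulting Selmer group in $H^1(\Gal_\QQ,W)$ and dual Selmer group in $H^1(\Gal_\QQ,W(1))$. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} gives
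\begin{equation}\label{E:GW}
n-n^*=3-h_\infty=\begin{cases}0&\text{if $L$ is real,}\\2&\text{otherwise.}\end{cases}
\end{equation}
We show that $n^*$ can be made zero.

Suppose that $n^*>0$. Choose cocycles $\phi$ and $\psi$ representing non-zero classes in the Selmer and dual Selmer groups. Fix $u\in\PSL_2(\FF_\ell)$ of order $\ell$. We claim that some $\sigma\in\Gal_\QQ$ lying over $(u,1)\in\Delta$ satisfies
\begin{equation}\label{E:cheb}
\phi(\sigma)\notin(u-1)W\quad\text{and}\quad\psi(\sigma)\notin(u-1)W(1).
\end{equation}
On $H:=\Gal(\Qbar/L(\mu_\ell))$, both cocycles are equivariant homomorphisms. Since $H^1(\Delta,W(1))=0$, the map $\psi|_H$ is non-zero and hence surjective. If $\phi|_H\neq0$, then $(\phi,\psi)$ maps $H$ onto $W\oplus W(1)$, because $W\not\cong W(1)$. We then get \eqref{E:cheb} by multiplying any $\sigma$ over $(u,1)$ by a suitable element of $H$. If $\phi|_H=0$, then $\phi$ comes from $H^1(\Delta,W)$ and its class stays non-zero on the Sylow subgroup $\langle u\rangle$. The first condition in \eqref{E:cheb} is then automatic, and the second is arranged as before.

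By the Chebotarev density theorem, there is an auxiliary prime $q\notin\Sigma$ at which both classes are non-zero. Add $q$ to $\Sigma$, and let $\xi$ lie in the new Selmer group. By global reciprocity, $\xi$ pairs trivially with $\psi$ at $q$. But $\psi$ spans the unramified part of $H^1(\calD_q,W(1))$, so $\xi$ is unramified at $q$. By (c), it is zero at $q$. The new Selmer group is thus contained in the old one and does not contain $\phi$. So $n$ has decreased, and so has $n^*$ by \eqref{E:GW}.

We may therefore assume that $n^*=0$. When the local conditions are formally smooth and the dual Selmer group vanishes, the global deformation ring is $\ZZ_\ell[\![t_1,\ldots,t_n]\!]$; see \cite[\S1]{Taylor}, and \cite[\S3]{Pat} for groups such as $\PGL_2$. In particular $\bar\vartheta$ lifts to $\PSL_2(\ZZ_\ell)$. For $\ell\geq5$, the lift is surjective by Serre's lemma.

For $\ell=3$ we have $n=2$. So there are nine allowed deformations to $\ZZ/9\ZZ$, and all of them lift to $\ZZ_3$. As $W$ is irreducible, one that is not surjective is given by a splitting of $\PSL_2(\ZZ/9\ZZ)\to\PSL_2(\FF_3)\cong\mathfrak A_4$. We have $H^1(\mathfrak A_4,W)=0$, since the normal four-group has no invariants on $W$. So at most one of the nine deformations fails to be surjective. A lift to $\ZZ_3$ that is surjective modulo $9$ is surjective, because $(I+3^jX)^3\equiv I+3^{j+1}X\pmod{3^{j+2}}$ for $j\geq1$. \qed

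\section{The primes $3$ and $5$}\label{S:35}

\begin{lemma}\label{L:3}
There is a surjection $\Gal_\QQ\to\PSL_2(\FF_3)$ that has obstruction $(-1,-3)$ and satisfies the hypotheses of Proposition~\ref{P:lift}.
\end{lemma}
\begin{proof}
Let $C$ be the cubic subfield of $\QQ(\mu_{61})$. Since $3^5\equiv-1\pmod{61}$, the prime $3$ is a cube modulo $61$, so $3$ splits in $C$ as $\mathfrak r_1\mathfrak r_2\mathfrak r_3$. By weak approximation, choose $\pi\in C^\times$ that is close to $1$ at the places over $2$, close to $(3,1,1)$ at $(\mathfrak r_1,\mathfrak r_2,\mathfrak r_3)$, and negative at exactly one real place.

Every ray class modulo $24\infty$ contains infinitely many primes of degree one. Multiplying $\pi$ by a totally positive element congruent to $1$ modulo $24$ does not change its square classes at the places above. We may thus assume that $(\pi)=\mathfrak r_1\mathfrak q$, where $\mathfrak q$ has degree one and lies over a prime $q\nmid 6\cdot61$.

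Let $\pi,\pi',\pi''$ be the conjugates of $\pi$ and put $L:=C(\sqrt{\pi\pi'},\sqrt{\pi\pi''})$. The valuations over $q$ show that $[L:C]=4$. The three quadratic subextensions are permuted cyclically by $\Gal(C/\QQ)$, so $L/\QQ$ is Galois with group $\mathfrak A_4\cong\PSL_2(\FF_3)$. By construction, $L$ is not real, has completion $\QQ_3(\sqrt3)$ at $3$, and is unramified at all primes other than $3$, $61$ and $q$. Its inertia groups at $61$ have order $3$.

By Lemma~\ref{L:obs}, the obstruction is non-trivial at $\infty$, is $(-1,3)_3=-1$ at $3$, and is trivial outside $\{3,q,\infty\}$. By reciprocity it is also trivial at $q$.
\end{proof}

\begin{lemma}\label{L:5}
There is a surjection $\Gal_\QQ\to\PSL_2(\FF_5)$ with obstruction $(-1,-3)$.
\end{lemma}
\begin{proof}
The polynomial $P(x):=x^3(x-5)^2-135$ is Eisenstein at $5$. We have $P'(x)=5x^2(x-3)(x-5)$, so its discriminant is $5^5P(0)^2P(3)P(5)=3^{12}5^8$. Its only roots modulo $7$ are $1$ and $2$, so its Galois group contains a $3$-cycle. The Galois group is therefore $\mathfrak A_5\cong\PSL_2(\FF_5)$.

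All critical values of $P$ are negative, so $P$ has just one real root, and the obstruction is non-trivial at $\infty$. It is trivial at primes not dividing $15$. A decomposition group at $5$ is solvable of order divisible by $5$, so it has order $5$ or $10$. Since $-1$ is a square in $\QQ_5$, Lemma~\ref{L:obs} shows that the obstruction is trivial at $5$. By reciprocity it is non-trivial at $3$.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and \ref{T:local} and Corollary~\ref{C:rings}}

\subsection{Proof of Theorem~\ref{T:local}}
Proposition~\ref{P:27} covers $\ell\neq3,5$. For $\ell=3$ and $5$, apply Proposition~\ref{P:lift} to the surjections of Lemmas~\ref{L:3} and \ref{L:5}. For odd $\ell$, a homomorphism to $\PSL_2(\ZZ_\ell)$ has the same obstruction as its reduction. \qed

\subsection{Proof of Theorem~\ref{T:main}}
Since $\delta(\vartheta_\ell)$ is the class of the cocycle $c$ of \eqref{E:cocycle}, there is a continuous map $s_\ell\colon\Gal_\QQ\to\SL_2(\ZZ_\ell)$ lifting $\vartheta_\ell$ with $s_\ell(\sigma)s_\ell(\sigma')=c(\sigma,\sigma')s_\ell(\sigma\sigma')$. As $c$ does not depend on $\ell$, the map $s:=(s_\ell)_\ell$ induces a homomorphism
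\[
\vartheta\colon\Gal_\QQ\to\PSL_2(\Zhat).
\]
Let $G\subseteq\SL_2(\Zhat)$ be the inverse image of $\vartheta(\Gal_\QQ)$, and put $Z:=\prod_\ell\{\pm I\}$.

The group $\SL_2(\ZZ_\ell)$ is generated by its two unipotent subgroups, which are pro-$\ell$. So a finite simple quotient of it has order $\ell$, or is $\PSL_2(\FF_\ell)$ with $\ell\geq5$. Lemma~\ref{L:indep} now gives $GZ=\SL_2(\Zhat)$. Since $Z$ is central of exponent $2$, the group $G$ contains every square. Each element of $Z$ is a square, so $G=\SL_2(\Zhat)$ and $\vartheta$ is surjective.

The abelianization of $\SL_2(\Zhat)$ is cyclic. So the field cut out by $\vartheta$ has only one quadratic subfield, which is $\QQ(\sqrt{-6})$ by \S\ref{S:27}. Hence $\vartheta$ remains surjective on $\Gal(\Qbar/\QQ(\sqrt{-3}))$. On this subgroup $c$ is trivial, so $s$ is a homomorphism. Its image contains every square, in particular $-I$, and is therefore $\SL_2(\Zhat)$. \qed

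\subsection{Proof of Corollary~\ref{C:rings}}
By hypothesis, $\ZZ$ maps onto the quotient of $R$ by its nilradical. So $R$ is a quotient of a ring
\[
R':=(\ZZ/N\ZZ)[x_1,\ldots,x_n]/(x_1,\ldots,x_n)^j.
\]
The map $\PSL_2(R')\to\PSL_2(R)$ is surjective, since $\SL_2(R)$ is generated by elementary matrices. We have $\PSL_2(R')=U\rtimes\PSL_2(\ZZ/N\ZZ)$ with $U$ nilpotent. By a theorem of Shafarevich \cite[IX, \S6]{NSW}, every finite split embedding problem over $\QQ$ with nilpotent kernel has a proper solution. The corollary now follows from Theorem~\ref{T:main}. \qed

\section{Proof of Theorems~\ref{T:powers} and \ref{T:forms}}

Keep the notation of \S\ref{SS:newforms} and fix $f\in\calF$. As in \cite{Serre72} and \cite{Z1}, we find the image of $\bar\rho_f$ by excluding each type of maximal subgroup in turn.

\subsection{Borel case}
Assume that $\bar\rho_f$ is a sum of two characters over $\overline\FF_p$. By the Kronecker--Weber theorem, the restriction of a character of $\Gal_\QQ$ to $\calI_3$ cannot have order $8$, so $(M,m)\neq(9,2)$. Likewise its restriction to $\calI_p$ is a power of $\chi_p$, which $\omega^{k-1}$ is not. A character of $\Gal_\QQ$ is determined by its restrictions to inertia groups, so Lemma~\ref{L:ram} gives
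\begin{equation}\label{E:red}
\bar\rho_f\cong1\oplus\varepsilon\chi_p^{k-1}\quad\text{or}\quad\bar\rho_f\cong\varepsilon\oplus\chi_p^{k-1}.
\end{equation}

Suppose that $S>1$. Let $q$ be its least prime factor and let $j$ be the order of $\varepsilon(q)$. Comparing eigenvalue ratios of $\Frob_q$ gives $\varepsilon(q)^{\pm1}q^{k-1}\equiv q^{\pm1}\pmod\p$ for some choice of signs. So $p$ divides $\Phi_j(q^k)$ or $\Phi_j(q^{k-2})$, where $\Phi_j$ is the cyclotomic polynomial. For the entries of Table~\ref{Tab} with $(M,m)\neq(9,2)$, these positive integers are less than $311$, apart from
\[
\Phi_4(3^3)=2\cdot5\cdot73,\qquad\Phi_3(2^5)=7\cdot151,\qquad\Phi_2(2^9)=3^3\cdot19.
\]
This contradicts $p\geq311$.

If $S=1$, then $k=3$ and $(M,m)=(9,6)$, so $\varepsilon(2)$ is a primitive sixth root of unity. By \eqref{E:red}, $a_2$ is congruent to $1+4\varepsilon(2)$ or $\varepsilon(2)+4$. Both numbers have absolute value $\sqrt{21}$, while $|a_2|\leq4$. So $\p$ divides a non-zero integer of $\QQ(\sqrt{-3})$ of norm at most $(4+\sqrt{21})^2<74$, which is again impossible.

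Hence $\bar\rho_f$ is irreducible. For $q\nmid MSp$, the number $a_q/\sqrt{\varepsilon(q)q^{k-1}}$ is real by \eqref{E:good}. It lies in $\Omega$ by Lemma~\ref{L:field}, since $k$ is odd and $m\mid12$. It thus lies in $\Omega^+$ and reduces into $\FF_p$. So the matrices $\pm\bar\rho_f(\sigma)/\sqrt{\det\bar\rho_f(\sigma)}$ form an irreducible subgroup of $\SL_2(\overline\FF_p)$ with traces in $\FF_p$. Such a subgroup is conjugate into $\SL_2(\FF_p)$. We may therefore view the projectivization of $\bar\rho_f$ as a homomorphism
\[
\vartheta_f\colon\Gal_\QQ\to\PSL_2(\FF_p),
\]
and its image lies in no Borel or Cartan subgroup.

\subsection{Cartan case}
Assume that the image lies in the normalizer $\mathcal N$ of a Cartan subgroup $\mathcal C$. We get a non-trivial character $\eta\colon\Gal_\QQ\to\mathcal N/\mathcal C\cong\{\pm1\}$. The elements of $\mathcal N-\mathcal C$ have order $2$ and trace $0$.

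Since $p\nmid|\mathcal N|$, Lemma~\ref{L:ram} shows that $\vartheta_f(\calI_q)=1$ for $q\mid S$ and that $\vartheta_f(\calI_p)$ is cyclic of order at least $31$. So $\eta$ is unramified outside $r$, and it must ramify at $r$. The group $\vartheta_f(\calI_r)$ is cyclic, of order $4$ if $(M,m)=(9,2)$ and of order $m$ otherwise. It follows that $\varepsilon$ is primitive and quadratic, and that $\eta=\varepsilon$.

For every such entry there is a prime $q\mid S$ with $\varepsilon(q)=-1$. One can take $q=2$ or $5$ when $M=3$, take $q=3$ when $M\in\{4,7\}$, and take $q=2$ when $M\in\{11,19\}$. Then $\bar\rho_f(\Frob_q)$ has trace $0$. But its trace is $(q+1)a_q$, which is a unit at $\p$.

\subsection{Exceptional case}
By Lemma~\ref{L:ram}(iv), the image has an element of order at least $31$, so it does not embed in $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. This exhausts the maximal subgroups of $\PSL_2(\FF_p)$; see \cite[\S2]{Serre72}. Hence $\vartheta_f$ is surjective. Let $K_f$ be the field that it cuts out, and note that $K_f=K_{\bar f}$.

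\subsection{Coincidences}

\begin{lemma}\label{L:same}
Let $f,g\in\calF$ with $K_f=K_g$. Then $f$ and $g$ belong to the same line of Table~\ref{Tab}. If they belong to the same entry, then $g\in\{f,\bar f\}$.
\end{lemma}
\begin{proof}
Every automorphism of $\PSL_2(\FF_p)$ is induced by $\PGL_2(\FF_p)$, so $\bar\rho_g\cong\bar\rho_f\otimes\psi$ for a character $\psi$. The ratio in Lemma~\ref{L:ram}(iv) is then the same for $f$ and $g$, up to inversion. Its order exceeds $2$, and divides $p-1$ in the first case of that lemma and $p+1$ in the second. So $f$ and $g$ fall in the same case. Their weights satisfy $k-1\equiv\pm(k'-1)$ modulo $p-1$ or $p+1$, and hence are equal.

The prime $r$ is the only prime other than $p$ at which the inertia group of $K_f$ is not a $p$-group. The pair $(M,m)$ is determined by $r$ and the order of this group. This proves the first assertion.

Now suppose that $f$ and $g$ belong to the same entry. By Lemma~\ref{L:ram}(i), $\psi$ is unramified outside $rp$. Multiplication by $\psi|_{\calI_p}$ preserves a pair of characters whose ratio has order greater than $2$, so $\psi$ is also unramified at $p$. If $\varepsilon_f$ is primitive, Lemma~\ref{L:ram}(ii) gives $\psi\in\{1,\varepsilon_f^{-1}\}$. If $(M,m)=(9,2)$, then $\psi^2=1$ by comparing determinants, and the same conclusion holds. Replacing $f$ by $\bar f$ if necessary, we may assume that $\bar\rho_f\cong\bar\rho_g$.

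Write $g=\sigma f$ with $\sigma\in\Gal_\QQ$. Comparing determinants gives $\varepsilon_f=\varepsilon_g$. For $q\mid S$, the $\p$-units $a_q(f)$ and $a_q(g)$ then agree up to sign. They are congruent, by comparing traces of $\Frob_q$, so they are equal. In the same way $b(f)=b(g)$ when $(M,m)=(9,2)$. By Lemma~\ref{L:field}, $\sigma$ fixes the coefficient field of $f$, so $g=f$.
\end{proof}

Each entry thus gives exactly $e$ fields.

\begin{lemma}\label{L:cong}
Take two entries $S$ and $S'$ on the same line, and a prime $q$ dividing $S$ but not $S'$. Let $e'$ be the integer attached to $S'$, and let $\nu$ be the number of fields that arise from both entries. Then
\[
p^\nu\leq\big(q^{k-2}(q+1)^2-1\big)^{e'}.
\]
\end{lemma}
\begin{proof}
We may assume that $\nu>0$. Put $B:=q^{k-2}(q+1)^2$. For a newform $g$ of the entry $S'$, put $x_g:=a_q(g)^2/\varepsilon_g(q)=|a_q(g)|^2$. As $\{g,\bar g\}$ runs over the $e'$ pairs, $x_g$ runs over the images of one algebraic integer under the embeddings of a real field of degree $e'$. By \eqref{E:good}, $0\leq x_g\leq4q^{k-1}<B$. So $\Pi:=\prod_{\{g,\bar g\}}(B-x_g)$ is a positive integer.

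Suppose that $K_g=K_f$ for a newform $f$ of the entry $S$. Evaluating $\tr^2/\det$ at $\Frob_q$ gives $x_g/q^{k-1}\equiv(q+1)^2/q$, that is, $x_g\equiv B\pmod\p$. Since $p$ is unramified in $\Omega$, it follows that $p^\nu$ divides $\Pi$.

As $p\nmid B$, the $x_g$ are non-zero, so their product is at least $1$. By the inequality of arithmetic and geometric means, their average is at least $1$. The same inequality then gives $\Pi\leq(B-1)^{e'}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:forms}}
It remains to count the fields. We apply Lemma~\ref{L:cong} to each pair of entries on a common line. In the following cases the bound is less than $311$, so $\nu=0$:
\begin{itemize}
\item $k=3$, with $S$ even and $S'$ odd. Here $q=2$ and $e'\leq2$, and the bound is at most $17^2$.
\item $k=3$, $M\in\{5,11\}$ and $(S,S')=(6,2)$. Here $q=3$ and the bound is $47$.
\item $k=7$ and $(S,S')=(2,1)$. Here $q=2$ and the bound is $287$.
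\end{itemize}
Nine pairs remain:
\[
\begin{array}{c|ccccccccc}
k&3&3&3&3&3&3&3&5&5\\
(M,m)&(3,2)&(7,2)&(7,6)&(7,6)&(7,6)&(9,2)&(9,2)&(3,2)&(9,2)\\
S,S'&10,14&30,6&6,2&10,2&10,6&14,2&5,7&10,2&5,1\\
q&5&5&3&5&5&7&5&5&5\\ \hline
\text{bound}&179^2&179^2&47^2&179^2&179^2&447&179^2&4499&4499
\end{array}
\]
Each of these bounds is less than $311^2$, so $\nu\leq1$. The number of distinct fields $K_f$ is therefore at least $59-9=50$. \qed

\subsection{Proof of Theorem~\ref{T:powers}}
If one of $2,3,5,7$ is a non-square modulo $p$, as happens for $p=5$ and $p=7$, then the theorems of Shih and Malle give infinitely many $\PSL_2(\FF_p)$-extensions of $\QQ$. Otherwise Theorem~\ref{T:forms} gives fifty.

By Proposition~\ref{P:lift}, we can embed each of fifty such fields in a $\PSL_2(\ZZ_p)$-extension. By Serre's lemma, the kernel of reduction is the only maximal open normal subgroup of $\PSL_2(\ZZ_p)$. Lemma~\ref{L:indep} shows that the compositum has group $\PSL_2(\ZZ_p)^{50}$, and $\PSL_2(\FF_p)^{50}$ is a quotient of this group. \qed

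\appendix
\section{Proofs of the lemmas in \S\ref{S:basics}}\label{A}

\subsection{Proof of Lemma~\ref{L:obs}}
Let $D=\vartheta(\calD_v)$ and let $\tilde D$ be its inverse image in $\SL_2(\FF_\ell)$. A normal subgroup $U\subseteq D$ of odd order lifts uniquely to a subgroup of $\tilde D$ of the same order, and the lift is normal. So $\delta_v$ is the obstruction to lifting along $\tilde D/U\to D/U$.

In (i), take $U=\vartheta(\calI_v)$; an unramified homomorphism always lifts. In (ii), the group $\tilde D/U$ is cyclic of order $4$, since $-I$ is the only involution in $\SL_2(\FF_\ell)$. The obstruction to embedding $\QQ_v(\sqrt d)$ in a cyclic quartic extension is $(-1,d)_v$. \qed

\subsection{Proof of Lemma~\ref{L:indep}}
Suppose by induction that $L_1\cdots L_{n-1}$ has the full product as its group. If this field meets $L_n$ non-trivially, then the intersection contains a Galois extension $K/\QQ$ with simple group. If the group has prime order, it is a quotient of $\Gal(L_i/\QQ)$ for some $i<n$. If it is non-abelian, then $K\subseteq L_i$ for some $i<n$. Both are excluded. \qed

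\subsection{Proof of Lemma~\ref{L:ram}}
By Carayol \cite{Car86}, the restriction of $\rho_f$ to $\calD_q$, for $q\neq p$, corresponds to the local component of $f$ at $q$. In particular, its conductor is the $q$-part of the level, and its traces on $\calI_q$ lie in the coefficient field and are independent of $\p$.

At $q\mid S$, the local component is an unramified twist of the Steinberg representation. With \cite[Theorem~4.6.17]{Miyake}, this gives (i). If $\varepsilon$ is primitive, the component at $r$ is a principal series with one unramified character, which gives (ii).

In (iii), the conductor exponent at $3$ is $2$, and the determinant is the non-trivial quadratic character on $\calI_3$. A twist of the Steinberg representation, or a principal series with exponents $(1,1)$, would have unramified determinant. A principal series with exponents $(2,0)$ would have determinant of conductor $9$. So the local representation is irreducible, and it is tame because its exponent is $2$. Its restriction to $\calI_3$ is thus $\theta\oplus\theta^3$ with $\theta^8=1$ and $\theta^4=\varepsilon\neq1$. Finally, $(\zeta+\zeta^3)^2=-2$ for every primitive eighth root of unity $\zeta$.

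The first claim of (iv) is due to Deligne and Fontaine; see \cite[Theorems~2.5 and 2.6]{Edix}. The ratio has order at least $(p-1)/(k-1)\geq31$. \qed

\subsection{Proof of Lemma~\ref{L:field}}
Let $E_0$ be the field generated by the numbers listed in the lemma. It is contained in the coefficient field of $f$. By Lemma~\ref{L:ram}, it is obtained from $\QQ(\varepsilon)$ by adjoining $\sqrt{\varepsilon(q)q}$ for each $q\mid S$, and also $\sqrt{-2}$ when $(M,m)=(9,2)$. So $E_0\subseteq\Omega$. Its degree over $\QQ(\varepsilon)$ is found as follows.
\begin{itemize}
\item If $m=2$, each prime dividing $S$ contributes a factor $2$. When $M=9$, the prime $2$ contributes one such factor whether or not it divides $S$.
\item If $m=4$, then $\varepsilon(2)=\pm i$, so $q=2$ contributes nothing. The prime $q=3$ contributes $\sqrt6$.
\item If $m=6$, each $q\neq3$ contributes a factor $2$. The prime $q=3$ occurs only for $M=7$, where $3\varepsilon(3)$ is a square in $\QQ(\sqrt{-3})$.
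\end{itemize}
In every case $E_0$ is non-real and $[E_0:\QQ]=2e$.

Let $d$ be the number of newforms of the entry with a given nebentypus $\varepsilon$. For odd $k\geq3$ and $N=MS$, the formula of Cohen and Oesterl\'e \cite{CO} reads
\[
\dim S_k(N,\varepsilon)=\frac{k-1}{12}N\prod_{q\mid N}\Big(1+\frac1q\Big)+\gamma_k\sum_{\substack{x\bmod N\\x^2+x+1\equiv0}}\varepsilon(x)-\frac12\prod_{q\mid N}\lambda_q.
\]
Here $\gamma_k=\frac13,0,-\frac13$ for $k\equiv0,1,2\pmod3$ respectively, and $\lambda_q=2$, except that $\lambda_3=4$ when $(M,m)=(9,2)$.

Each term is a constant times a product of local factors. Removing the oldforms lowers each local factor at $q\mid S$ by $2$. When $(M,m)=(9,2)$, it also subtracts twice the factor for level $3$ from the factor for level $9$. We obtain
\begin{equation}\label{E:dim}
d=\frac{k-1}{12}\,\alpha\prod_{q\mid S}(q-1)+\gamma_k\,\beta\prod_{q\mid S}w_q-\kappa.
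\end{equation}
Here $(w_2,w_3,w_5,w_7)=(-2,-1,-2,0)$. We have $\kappa=1$ if $S=1$ and $\varepsilon$ is primitive, and $\kappa=0$ otherwise. The constants $\alpha$ and $\beta$ are as follows.
\[
\begin{array}{c|rrrrrrrrrrr}
M&3&4&5&7&7&9&9&11&13&19&19\\
m&2&2&4&2&6&2&6&2&4&2&6\\ \hline
\alpha&4&6&6&8&8&4&12&12&14&20&20\\
\beta&1&0&0&2&-1&-2&0&0&2&2&2
\end{array}
\]
Substituting each entry of Table~\ref{Tab} into \eqref{E:dim} gives $d=2e$ when $m=2$, and $d=e$ when $m\in\{4,6\}$. For example, $k=3$, $(M,m)=(7,2)$ and $S=30$ give $d=\frac{32}3-\frac83=8$. Thus $d=[E_0:\QQ(\varepsilon)]$ in every case.

The orbit of $f$ under $\Gal(\Qbar/\QQ(\varepsilon))$ has at least $[E_0:\QQ(\varepsilon)]$ elements and at most $d$. So it consists of all $d$ newforms, and the coefficient field is $E_0$. Since $(\ZZ/M\ZZ)^\times$ is cyclic, its characters of order $m$ are Galois conjugate. Hence the newforms of the entry make up a single orbit. \qed

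\end{document}
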